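\documentclass[reqno,10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathbb M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
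\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\ol}{\overline}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\newcommand{\Orth}{\mathrm O}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\spn}{sp}
\DeclareMathOperator{\disc}{disc}

\title{The geometric distribution of Selmer groups in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n$ be a positive integer and $C$ a curve of genus $g$ over $\F_q$. For large $q$, we determine the joint distribution of the rank and the $n$-Selmer group of the elliptic curves of height $d\ge 2g+2$ over $\F_q(C)$. As $d\to\infty$ it tends to the Bhargava--Kane--Lenstra--Poonen--Rains distribution. The characteristic $p$ is arbitrary; in particular it may divide $n$. Feng, Landesman and Rains treated the case $C=\mathbb P^1$, $\gcd(q,2n)=1$. The main new ingredient is a computation of the integral $p$-adic monodromy of the flat cohomology of elliptic surfaces.
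\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Selmer statistics over function fields}
Poonen--Rains \cite{PR} and Bhargava--Kane--Lenstra--Poonen--Rains \cite{BKLPR} proposed a distribution for the rank and the $n$-Selmer group of a random elliptic curve over a global field. Their prediction makes no exception for $n$ divisible by the characteristic. For results on the average size of $\Sel_n$ over function fields when $n\le5$, see \cite{dJ,HLN,Ach,BSW}.

Building on \cite{Lan}, Feng, Landesman and Rains \cite[Theorem 1.1]{FLR} obtained the whole predicted distribution over $\F_q(t)$, letting first $q$ and then the height tend to infinity. They assume $\gcd(q,2n)=1$. In quadratic twist families, Ellenberg--Landesman \cite{EL} treated the opposite order of limits, and Landesman--Levy \cite{LL} computed moments for fixed large $q$. These works also assume $\gcd(q,2n)=1$, and all of them rely on a comparison with topology over $\mathbb C$.

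In this paper we remove that hypothesis from the theorem of \cite{FLR}, and we replace $\mathbb P^1$ by an arbitrary curve. At the characteristic, the Selmer group turns out to be governed by a smaller lattice than the one seen over $\mathbb C$. The distribution at fixed height is therefore different there, although its limit is still the predicted one.

\subsection{Statement of results}

\subsubsection{Some notation}
Throughout, $C$ is a smooth, projective, geometrically connected curve of genus $g$, and $p$ is the characteristic. The \emph{height} of an elliptic curve over $\F_q(C)$ is one twelfth of the degree of its minimal discriminant. Selmer groups are defined by flat cohomology. We write $(\rk,\Sel_n)^d_C$ for the distribution of $(\rk E,\Sel_n(E))$ when $E$ is drawn uniformly from the isomorphism classes of height $d$. Total variation distance is denoted by $\dTV$.

\subsubsection{The BKLPR distribution}
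Let $\mathscr T_{r,\ell}$ be Delaunay's distribution for $\Sha[\ell^\infty]$ in rank $r$, as in \cite[Theorem 1.6]{BKLPR}. Choose $r\in\{0,1\}$ uniformly, and then choose independent groups $G_\ell$ from $\mathscr T_{r,\ell}$ for the primes $\ell\mid n$. We denote by $\mathrm{BKLPR}_n$ the distribution of
\[
\Bigl(r,\ (\Z/n)^r\oplus\bigoplus_{\ell\mid n}G_\ell[n]\Bigr).
\]

\subsubsection{Main result}

\begin{theorem}\label{thm:main}
Fix $g\ge0$, $n\ge1$ and $d\ge2g+2$, and put $N=12d+4g-4$. For every prime power $q$ and every curve $C/\F_q$ of genus $g$,
\[
\dTV\bigl((\rk,\Sel_n)^d_C,\ \mathrm{BKLPR}_n\bigr)=O\bigl(2^{-(5d-1)^2}\bigr)+O_{g,n,d}\bigl(q^{-1/N^2}\bigr),
\]
where the first implied constant is absolute. In particular, with $q$ running over all prime powers,
\[
\lim_{d\to\infty}\ \limsup_{q\to\infty}\ \sup_{C/\F_q}\ \dTV\bigl((\rk,\Sel_n)^d_C,\ \mathrm{BKLPR}_n\bigr)=0.
\]
\end{theorem}

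\subsubsection{The distribution at fixed height}
We deduce Theorem \ref{thm:main} from an exact description at each height. Let $a(C)\le g$ be the dimension of the kernel of the Cartier operator on $H^0(C,\Omega^1_C)$. Put $\epsilon=a(C)$ if $p=2$, and $\epsilon=0$ otherwise. For each prime $\ell$ set
\begin{equation}\label{eq:ranks}
N_\ell=\begin{cases}12d+4g-4&\text{if }\ell\ne p,\\ 10d+2g-2-2\epsilon&\text{if }\ell=p.\end{cases}
\end{equation}

\begin{definition}\label{def:model}
Let $\Lambda_\ell$ be $\Z_\ell^{N_\ell}$ with the split form $Q=\sum x_iy_i$. Let $\spn$ be the spinor norm, which sends the reflection in $v$ to the square class of $Q(v)$. For $c$ a power of $p$, possibly $c=1$, put
\[
H_c=\Bigl\{\gamma\in\prod_\ell\Orth(\Lambda_\ell):\ \det\gamma_\ell\text{ is independent of }\ell,\quad \spn(\gamma_\ell)=c^{\,d+g-1}\text{ for all }\ell\ne p\Bigr\}.
\]
This is a coset of the compact group $H_1$. For Haar random $\gamma\in H_q$, define $r\in\{0,1\}$ by $\det\gamma_\ell=(-1)^r$. The \emph{random kernel model} $\mathrm{RK}_n$ is the distribution of
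$\bigl(r,\ \ker(\gamma-1\mid\prod_\ell\Lambda_\ell/n)\bigr)$.
\end{definition}

\begin{theorem}\label{thm:fixed}
In the setting of Theorem \ref{thm:main},
\[
\dTV\bigl((\rk,\Sel_n)^d_C,\ \mathrm{RK}_n\bigr)=O_{g,n,d}\bigl(q^{-1/N^2}\bigr).
\]
Outside a proportion $O_{g,d}(q^{-1/N^2})$ of the elliptic curves of height $d$, the analytic rank is at most $1$, it equals the algebraic rank, and $\Sha$ is finite.
\end{theorem}

For $g=0$ and $\gcd(q,2n)=1$, the model is that of \cite[Theorem 6.1]{FLR}.

\subsubsection{Some consequences}

\begin{corollary}\label{cor:p}
Fix a prime $p$ and $d\ge2$, and consider elliptic curves of height $d$ over $\F_q(t)$ as $q\to\infty$ through powers of $p$.
\begin{enumerate}
\item $\Sel_{p^e}(E)$ converges in distribution to the fixed subgroup of a uniform element of the split orthogonal group $\Orth_{10d-2}(\Z/p^e)$.
\item Conditionally on $\rk E=r\in\{0,1\}$, the probability that $\Sha(E)[p^\infty]$ is isomorphic to a given finite group $G$ has a limit. This limit tends to $\mathscr T_{r,p}(G)$ as $d\to\infty$.
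\end{enumerate}
\end{corollary}

Thus $\dim\Sel_p\le10d-2$ with limiting probability one. By contrast, for $\ell\ne p$ the probability that $\dim\Sel_\ell=12d-5$ stays bounded away from zero.

\begin{remark}
The conjecture of \cite{BKLPR} concerns a fixed $q$, and we do not prove it: our error term in $q$ is not uniform in $d$. We also make no claim about moments when $p\mid n$, since we do not bound $\Sel_p$ on the small set of curves that we discard.
\end{remark}

\subsection{Overview of the proof}
As in \cite{FLR}, we write $\Sel_n$ as the fixed space of Frobenius on a local system, compute the monodromy, and apply Chebotarev. Two difficulties arise at $p$.

First, the flat cohomology $H^2(X,\mu_{p^e})$ is not locally constant in smooth families of elliptic surfaces. It becomes so where the formal Brauer group has constant finite height, and we compute the generic height in Proposition \ref{prop:height}. Generic finiteness of this height is closely related to the generic vanishing of $\mu$-invariants proved in \cite{LLSTT}. General representability theorems for flat cohomology appear in \cite{BO}; we prove what we need directly.

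Second, the local system can ramify where the height jumps, so a Lefschetz pencil does not show that the vanishing cycles span. Instead, we extend the Selmer space over singular Weierstrass surfaces. Purity for the Brauer group \cite{CS} shows that a class orthogonal to the vanishing cycles extends to these surfaces. We then take a surface of height $d-1$, make its equation non-minimal at a moving point, and show that no nonzero class extends along the resulting curve in moduli space.

The remaining group theory is modeled on the theory of vanishing lattices of Ebeling and Janssen; see \cite{Bea}, and \cite{Lon} for complex elliptic surfaces. The argument never lifts to characteristic zero, so it also handles $\ell\ne p=2$.

\subsection{Outline of the paper}
Section \ref{sec:spaces} constructs the Selmer spaces, and Section \ref{sec:monodromy} computes their monodromy. Section \ref{sec:kernels} compares random kernels with the BKLPR distribution. The results above are proved in Section \ref{sec:proofs}.

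\section{Selmer spaces in arbitrary characteristic}\label{sec:spaces}

\subsection{The space of Weierstrass equations}
Let $C_T\to T$ be a family of curves of genus $g$ over an excellent noetherian scheme, and $L$ a line bundle on $C_T$ of relative degree $d\ge1$. Sections $a_i\in H^0(L^i)$ define a flat family of plane cubics $X\to C_T$ by
\[
y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6 .
\]
We allow non-minimal equations, and even identically vanishing discriminant. The smooth locus of $X\to C_T$ is the group scheme $\cG=\Pic^0_{X/C_T}$, with Lie algebra $L^{-1}$.

In characteristic $p$, the formal Brauer group \cite{AM} of $X$ is $\Phi(X)=H^1(C_T,\widehat\cG)$. Since $H^0(L^{-1})=0$ on every fiber, it is a formal Lie group over $T$ of dimension
\[
p_g=h^1(L^{-1})=d+g-1.
\]
We call its height $h(X_t)\le\infty$ the \emph{Brauer height}. It is upper semicontinuous in $t$.

Suppose $C$ is a curve with a rational point and $d\ge2g+1$. Using a Poincar\'e bundle, the tuples $(L,a_1,\dots,a_6)$ are parametrized by a vector bundle $\cW=\cW_d$ over $\Pic^d_C$. Let $\cX\to\cW$ be the universal surface, $\Sigma\subset\cX$ the locus where this map is not smooth, and $\cD\subset\cW$ the image of $\Sigma$.

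\begin{lemma}\label{lem:disc}
Over an algebraically closed field the following hold.
\begin{enumerate}
\item $\cX$ is smooth, and $\Sigma$ is smooth and irreducible of codimension $3$.
\item $\cD$ is an irreducible divisor. The surface over its geometric generic point has exactly one singular point, and this lies in a fiber of type $I_2$.
\item At a general point of $\cW$, the discriminant and the Hasse invariant are squarefree.
\end{enumerate}
\end{lemma}

\begin{proof}
The family is smooth along the zero section. Elsewhere, write the equation as $f=0$ and let $t$ be a coordinate on $C$. At a given point $(t,x,y)$, the conditions $f=f_x=f_y=f_t=0$ can be solved for $a_6(t),a_4(t),a_3(t),a_6'(t)$. So they are four independent affine linear conditions on the $a_i$, which gives (1).

Two singular points of one surface lie over different points of $C$, and impose eight independent conditions. Such pairs therefore form a family of dimension $\dim\cW-2$, whereas $\dim\Sigma=\dim\cW-1$. The open condition that the singular point lie in an $I_2$ fiber holds when the equation agrees with $y^2+xy=x^3+t^2$ modulo $t^3$ in $a_3,a_4,a_6$ and modulo $t$ in $a_1,a_2$. This gives (2).

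The discriminant and the Hasse invariant define reduced hypersurfaces in $\mathbb A^5$, the latter by Igusa's theorem. The $1$-jets meeting such a hypersurface non-transversally have codimension $2$. Since $L$ is very ample, (3) follows.
\end{proof}

\subsection{The Selmer space}
Let $\pi\colon Y\to C_T$ be either $X$ itself or, when the surfaces $X_t$ have only rational double points, a simultaneous minimal resolution of $X$. The latter may be an algebraic space. Let $\cP\subset\Pic_{Y/C_T}$ be the subgroup of total degree $0$. It is smooth and contains $\cG$ as an open subgroup, with equality if $Y=X$. For a $T$-scheme $T'$ put
\[
\cS_n(T')=\mathbb H^1_{\text{\'et}}\bigl(C_{T'},\ \cP\xrightarrow{\,n\,}\cP\bigr),
\]
where the complex sits in degrees $0$ and $1$. We write $\cS_n^Y$ when $Y$ needs to be specified.

\begin{proposition}\label{prop:space}
\begin{enumerate}
\item There is a decomposition, compatible with base change,
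\[
H^2_{\mathrm{fl}}(Y,\mu_n)=H^2_{\mathrm{fl}}(C_T,\mu_n)\oplus H^0(T,\Z/n)\oplus\cS_n(T).
\]
\item $\cS_n$ is a group algebraic space, locally of finite type over $T$. If $n$ is invertible on $T$ it is \'etale, and we put $\cF_n=\cS_n$.
\item Suppose $n=p^e$, $T$ is reduced of characteristic $p$, and the Brauer height has a constant finite value $h$. Then $\cS_n$ is an extension of an \'etale group space $\cF_n$ by a finite flat infinitesimal group. Consequently
\begin{equation}\label{eq:perf}
\cF_n(T')=\varinjlim_a\ \cS_n\bigl(T'^{1/p^a}\bigr)
\end{equation}
for every reduced, quasi-compact, separated $T$-scheme $T'$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The zero section $O$ splits $\tau_{\le1}R\pi_*\mathbb G_m$ as $\mathbb G_m\oplus(\Z\times\cP)[-1]$. By the Kummer sequence it suffices to know that $R^2\pi_*\mathbb G_m$ is torsion free. This says that a $\mu_n$-gerbe on a proper flat curve over an excellent strictly henselian ring carries a twisted line bundle. One exists on the closed fiber by \cite[Corollaire 5.8]{Gro}. It deforms because $H^2(\cO)=0$, and Grothendieck existence and Artin approximation apply.

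(2) The stack $[\cP/\cP]$, with $\cP$ acting through multiplication by $n$, is smooth and quasi-separated over $C_T$ with affine stabilizers. By \cite[Theorem 1.3]{HR}, the Weil restriction of such a stack along the proper flat map $C_T\to T$ is algebraic and locally of finite type. Its objects are classified by $\cS_n$, and their automorphism groups are $\cP(C_{T'})[n]$.

These automorphism groups are trivial. Indeed, their Lie algebras lie in $H^0(L^{-1})=0$. Over an algebraically closed field, a torsion section of $\cP$ has degree $0$ on every fiber component, so it is a section $P$ of $\cG$. If $P\ne O$ then $(P-O)^2\le-2d$, so no multiple of $P-O$ comes from $C$. Thus
\begin{equation}\label{eq:torsionfree}
\cP(C)\text{ is torsion free},
\end{equation}
and $\cS_n$ is an algebraic space. A small extension of Artin rings with kernel $I$ changes the sheaf $\cP$ by $L^{-1}\otimes I$. Hence the tangent and obstruction spaces of $\cS_n/T$ are the kernel and cokernel of $n$ on $H^1(L^{-1})$. Both vanish if $n$ is invertible.

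(3) Now both spaces have dimension $p_g$. So $\cS_n$ is cut out, formally at each point, by $p_g$ equations in $p_g$ variables over $T$. The completion of a fiber at the origin is $\Phi[n]$, which is finite of order $n^h$. The fibers are groups, so they have dimension $0$. The equations therefore form a regular sequence on fibers, and $\cS_n$ is flat.

The kernel of the $eh$-fold relative Frobenius of $\cS_n$ is finite over $T$, with fibers $\Phi[n]$. It is flat, since its degree is constant and $T$ is reduced. The quotient $\cF_n$ is flat with \'etale fibers. Finally, a torsor under an infinitesimal group has a unique section over a perfect scheme, which gives \eqref{eq:perf}.
\end{proof}

We regard $\cF_n$ as an \'etale sheaf on $T$. Its stalk at an algebraically closed point $t$ is $\cS_n(t)$.

\subsection{The relation with Selmer groups}
If $Y$ is smooth over an algebraically closed field, let $\Lambda_\ell(Y)\subset H^2_{\mathrm{fl}}(Y,\Z_\ell(1))$ be the orthogonal complement of the zero section and a fiber. These two classes span a unimodular plane, so $\Lambda_\ell(Y)$ is also the quotient by that plane.

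\begin{proposition}\label{prop:lattice}
Let $Y\to T$ be smooth. Suppose that $\ell$ is invertible on $T$, or that $\ell=p$ and we are in the situation of Proposition \ref{prop:space}(3). Then $\Lambda_\ell(Y_t)$ is a unimodular $\Z_\ell$-lattice, of rank $N=12d+4g-4$ in the first case and $N-2h$ in the second. The sheaf $\cF_{\ell^e}$ is locally constant with stalks $\Lambda_\ell(Y_t)/\ell^e$, and specialization preserves the pairing.
\end{proposition}

\begin{proof}
By \eqref{eq:torsionfree}, $H^1_{\mathrm{fl}}(Y_t,\mu_n)=\Pic(C_t)[n]$. Noether's formula then gives $b_2(Y_t)=N+2$. For invertible $\ell$ the result follows from Poincar\'e duality and smooth proper base change.

Let $\ell=p$, and write $H^i_e=H^i_{\mathrm{fl}}(Y_t,\mu_{p^e})$. We use flat duality \cite[Theorem 1.11]{Mil}. It says that $H^i_e$ is an extension of a finite group $D^i$ by the points of a connected perfect unipotent group $U^i$, that cup product makes $D^i$ dual to $D^{4-i}$, and that $U^i$ is dual to $U^{5-i}$.

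The fibers of $\cS_{p^e}$ have dimension $0$, so $U^2=0$ and hence $U^3=0$. Thus $H^2_e$ is finite and self-dual, $H^3_e$ is dual to $\Pic(C_t)[p^e]$, and $H^4_e=0$. The sequence $0\to H^i_a\to H^i_{a+b}\to H^i_b\to0$ is exact for $i=1$. It is exact for $i=3$ by counting, and therefore also for $i=2$. So $\varprojlim H^2_e$ is a unimodular lattice with quotients $H^2_e$.

The rank of this lattice is the multiplicity of the slope $1$ in $H^2_{\mathrm{crys}}$ \cite[II.5.5]{Ill}. The slopes less than $1$ have total multiplicity $h$ \cite{AM}, and by duality so do the slopes greater than $1$. This gives the rank $N-2h$.

Let $R$ be a strictly henselian discrete valuation ring over $T$, with fraction field $K$. Then $Y_R$ is regular, so $\Pic(Y_R)=\Pic(Y_K)$ and $\Br(Y_R)\subset\Br(Y_K)$. Hence $\cS_{p^e}(R)\to\cS_{p^e}(K)$ is injective, and likewise for each $R^{1/p^a}$. By \eqref{eq:perf}, the specialization maps of $\cF_{p^e}$ are injective. All stalks have the same finite order, so the sheaf is locally constant.

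For the pairing, let $R'$ be the perfection of $R$, and send two classes to $H^2_{\mathrm{crys}}(Y_{R'}/W_e(R'))$ by $d\log$. Their product is the class of a point times some $c\in W_e(R')$, and $c$ gives the pairing on both fibers. Its generic value lies in $W_e(\F_p)$, so $c$ is constant.
\end{proof}

\begin{lemma}\label{lem:selmer}
Let $X/\F_q$ have squarefree discriminant and generic fiber $E$. If $p\mid n$, assume $h(X)<\infty$. Then
\[
\Sel_n(E)\simeq\ker\Bigl(\Frob-1\Bigm|\prod_{\ell\mid n}\Lambda_\ell(X_{\ol\F_q})/n\Bigr).
\]
\end{lemma}

\begin{proof}
The right side is $\cS_n(\F_q)$. By Proposition \ref{prop:space}(1) and the Kummer sequence, this is an extension of $\Br(X)[n]$ by $E(\F_q(C))/n$. Since $\Br(X)=\Sha(E)$ \cite[\S4]{Gro}, so is $\Sel_n(E)$. By \eqref{eq:torsionfree} the subgroup is free over $\Z/n$, hence injective, and both extensions split.
\end{proof}

\subsection{The generic Brauer height}

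\begin{proposition}\label{prop:height}
For $d\ge2g+1$, the minimum of the Brauer height on $\cW_d$ is $p_g+\epsilon$.
\end{proposition}

\begin{proof}
Work over an algebraically closed field $k$. Let $\M$ be the Cartier module of $\Phi(X)$. The operator $V$ is injective, and $\M/V\M=H^1(L^{-1})$. On this quotient $F$ acts by $\xi\mapsto A\xi^p$, where $A$ is the Hasse invariant. Moreover
\[
h(X)=\dim\M/p\M=p_g+\dim\M/F\M .
\]

Suppose that $a_1$ has reduced divisor $D$, and identify $L$ with $\cO(D)$ so that $a_1=1$. Let $\mathfrak a=H^0(C,d\cO_C)$, a space of dimension $a(C)$. The exact sequence
\[
0\to\cO(-D)\xrightarrow{\ f\mapsto f^p\ }\cO(-D)\xrightarrow{\ d\ }d\cO_C\to0
\]
identifies $\mathfrak a$ with the kernel of $\xi\mapsto\xi^p$ on $H^1(\cO(-D))$. Explicitly, if $\omega=df_i$ locally with $f_i\in\cO(-D)$, then $\omega$ corresponds to the cocycle $\xi_\omega=(f_i-f_j)^{1/p}$. By Serre duality, the cokernel of $\xi\mapsto\xi^p$ is dual to the space of locally exact forms in $H^0(\Omega_C^1(D))$. Such forms have no simple poles, so this space is again $\mathfrak a$.

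Fix local coordinates at the points of $D$. Let $j\in\{1,2\}$, and let $b\in H^0(\cO((j+1)D))$ have coefficient $b_P$ in degree $-(j+1)$ at $P\in D$. For $j=1$, and also for $j=p=2$, the cocycle $b\,\xi_\omega^{pj}$ is the coboundary of $(bf_i^j)$. So for $\omega,\eta\in\mathfrak a$, in the two cases used below,
\begin{equation}\label{eq:residue}
\langle b\,\xi_\omega^{pj},\eta\rangle=\pm\sum_{P\in D}\operatorname{Res}_P(bf_i^j\eta)=\pm\sum_{P\in D}b_P\,\omega(P)^j\,\eta(P).
\end{equation}
Since $d>2g-2$, the $b_P$ can be prescribed freely, and evaluation $\mathfrak a\to k^D$ is injective. Choose $a(C)$ points of $D$ on which evaluation is bijective. With $b_P=1$ at these points and $b_P=0$ at the others, the pairing \eqref{eq:residue} is nondegenerate.

\emph{The case $p$ odd.} Take $j=1$, and consider $y^2+xy=x^3+\lambda bx^2$ for $\lambda\in k$. Its Hasse invariant is
\[
(1+4\lambda b)^{(p-1)/2}=1-2\lambda b+O(\lambda^2).
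\]
By \eqref{eq:residue}, the term of $F$ linear in $\lambda$ maps the kernel of the constant term bijectively to its cokernel. So $F$ is bijective on $\M/V\M$ for general $\lambda$, and $h=p_g$.

\emph{The case $p=2$.} Here $A=a_1=1$, so $\dim\M/F\M\ge a(C)$. This holds on a dense open subset of $\cW$, hence everywhere. The operator $V^{-1}F$ induces a semilinear map $\theta$ from the kernel to the cokernel of $F$ on $\M/V\M$. If $\theta$ is bijective then $V\M\subset F\M+V^2\M$. Completeness then gives $V\M\subset F\M$, so that $\dim\M/F\M=a(C)$.

It remains to make $\theta$ bijective. We have $\M/V^2\M=H^1(C,\mathcal M/V^2\mathcal M)$, where $\mathcal M$ is the sheaf of $2$-typical curves in $\widehat\cG$. Let $\zeta$ be the $2$-typical part of the curve given by the coordinate $-x/y$. Sections of $\mathcal M/V^2\mathcal M$ are written uniquely as $[u]\zeta+V[w]\zeta$ with $u,w\in L^{-1}$. The structure equation is
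\[
F\zeta\equiv[a_1]\zeta+V[v_2]\zeta\pmod{V^2}.
\]
Here $v_2$ is $a_3$ plus a polynomial in $a_1,a_2$, because $v_2$ has weight $3$ and $y^2+y=x^3$ has a formal group of height $2$. The addition law modulo $V^2$ involves only $a_1$.

Replacing $a_3$ by $a_3+\lambda b$ therefore leaves the sheaf unchanged, and adds $V[\lambda bu^4]\zeta$ to $F([u]\zeta+V[w]\zeta)$. So it adds $\xi\mapsto\lambda b\,\xi^4$ to $\theta$. By \eqref{eq:residue} with $j=2$, the result is bijective for general $\lambda$.
\end{proof}

Let $\cW^h\subset\cW$ be the dense open subset where this minimum is attained, and put $\cW^\circ=\cW^h\setminus\cD$. On $\cW^\circ$ we have, for every prime $\ell$, a local system of lattices $\Lambda_\ell(X)$ whose rank is the number $N_\ell$ of \eqref{eq:ranks}.

\section{The monodromy of Selmer spaces}\label{sec:monodromy}

In this section $d\ge2g+2$, so $N_\ell\ge18$. We give $\Lambda_\ell(X)$ the bilinear form $B$ equal to minus the intersection form, and put $Q(x)=B(x,x)/2$. A \emph{root} is a vector with $Q(\delta)=1$, and $r_\delta(x)=x-B(x,\delta)\delta$ is its reflection. We write $\Omega$ for the joint kernel of the Dickson invariant and the spinor norm. Over $\Z_\ell$, the Dickson invariant carries the same information as the determinant.

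\begin{theorem}\label{thm:monodromy}
Let $C/\F_q$ have a rational point. Each lattice $\Lambda_\ell(X)$ is isometric to the split lattice $\Lambda_\ell$ of Definition \ref{def:model}. The image of $\pi_1(\cW^\circ_{\ol\F_q})$ in $\prod_\ell\Orth(\Lambda_\ell)$ is $H_1$, and the Frobenius of every point of $\cW^\circ(\F_q)$ lies in $H_q$.
\end{theorem}

The proof is completed in \S\ref{ss:finish}. Until then we work over $k=\ol\F_q$ with a single prime $\ell$.

\subsection{Notation for specialization}
Put $\cU=\cW$ if $\ell\ne p$, and $\cU=\cW^h$ if $\ell=p$. The sheaves $\cF_{\ell^e}$ of the Weierstrass family are defined on all of $\cU$, including the singular surfaces.

Let $\ol\cU$ be the normalization of $\cU$ in an algebraic closure of its function field, and $\Lambda$ the lattice at the generic point of $\ol\cU$. We write $\bar\Lambda=\Lambda/\ell$, and $\bar x$ for the reduction of $x$. For $s\in\ol\cU$ the local ring $\cO_s$ is strictly henselian, so there are specialization maps
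\[
\iota_s\colon(\cF_{\ell^e})_s\to\Lambda/\ell^e .
\]
Their images are fixed by the inertia group $I_s$.

Suppose $X_s$ has only rational double points. By Artin \cite{Art}, the family over the strict henselization of $\cU$ at $s$ has a simultaneous minimal resolution $Y$ after a finite surjective base change. In particular it has one over $\cO_s$. Proposition \ref{prop:lattice} then gives an isometry $\Lambda_\ell(Y_s)\simeq\Lambda$.

\subsection{Vanishing cycles}
Call $v\in\ol\cU$ \emph{nodal} if it lies over the generic point of $\cD$. (We will see in \S\ref{ss:nonminimal} that $\cD$ meets $\cW^h$.) For nodal $v$, the surface $Y_v$ has one exceptional curve $\Theta$. Its class is a root $\delta_v\in\Lambda$.

\begin{lemma}\label{lem:PL}
For nodal $v$, the map $\iota_v$ is injective with image $\delta_v^\perp\subset\Lambda/\ell^e$. The image of $I_v$ in $\Orth(\Lambda)$ is $\{1,r_{\delta_v}\}$. In particular, $\delta_v$ is independent of $Y$ up to sign.
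\end{lemma}

\begin{proof}
Put $n=\ell^e$. On the closed fiber, $\cP/\cG$ is a skyscraper sheaf, identified with $\Z$ by the degree on $\Theta$. This gives an exact sequence
\[
0\to\cS^X_n(v)\to\cS_n^Y(v)\xrightarrow{\ \deg_\Theta\ }\Z/n,
\]
which is the first assertion. It follows that $I_v$ fixes $\delta_v^\perp\subset\Lambda$, so each of its elements acts as $1$ or $r_{\delta_v}$. We must show that the reflection occurs.

Let $R\subset\cO_v$ be the strict henselization of $\cU$, and $x$ the singular point. \'Etale locally at $x$, the family is $uw=\phi(t)$ with $\phi\in R[t]$ monic quadratic. The polynomial $\phi$ is separable because the generic surface is smooth. It is irreducible because $\cX$ is regular. Choose $\sigma\in I_v$ exchanging its roots $t_1,t_2$.

Let $\alpha\in\Lambda/n$. Choose a finite normal extension $R'$ of $R$ over which $t_1$, $Y$, $\alpha$ and $\sigma\alpha$ are defined. Let $U$ be the punctured spectrum of the strict henselization of $X_{R'}$ at $x$. Since $Y\to X_{R'}$ is a small resolution, the degree on $\Theta$ identifies $\Pic(U)$ with $\Z$. A generator is the divisor $D_1=\{u=t-t_1=0\}$. The divisor $D_1+\sigma D_1$ is principal, so $\sigma$ acts on $\Pic(U)$ by $-1$.

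By definition of $\cS_n$, the class $\alpha\in H^2_{\mathrm{fl}}(Y,\mu_n)$ comes from a line bundle \'etale locally on $C_{R'}$. So its restriction to $U$ lies in $\Pic(U)/n\subset H^2_{\mathrm{fl}}(U,\mu_n)$, where it equals $\deg_\Theta\alpha$. This restriction commutes with $\sigma$, since a class on the regular scheme $X_{R'}\setminus x$ is determined by its generic fiber. Therefore $B(\sigma\alpha,\delta_v)=-B(\alpha,\delta_v)$ for all $\alpha$ and all $e$, and $\sigma$ acts nontrivially.
\end{proof}

Let $\Delta\subset\Lambda$ be the set of all $\pm\delta_v$. It is a single orbit of the compact monodromy group. So it is closed, and it is stable under its own reflections. For $s\in\ol\cU$, let $\bar\Delta_s\subset\bar\Lambda$ consist of the $\pm\bar\delta_v$ for which $v$ specializes to $s$. We make any subset of $\bar\Lambda$ into a graph by joining $x$ and $y$ when $B(x,y)\ne0$.

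\begin{proposition}\label{prop:purity}
For every $s\in\ol\cU$, the map $\iota_s$ identifies $(\cF_\ell)_s$ with $\bar\Delta_s^\perp$. If the singular locus of $X_s$ is nonempty and connected, then so is $\bar\Delta_s$.
\end{proposition}

\begin{proof}
Let $T$ be the strict henselization of $\cU$ at $s$, and $T^\circ\subset T$ an open subset whose complement has codimension at least $2$. We claim that $\cF_\ell(T)=\cF_\ell(T^\circ)$.

By Proposition \ref{prop:space}, it suffices to show that $H^2_{\mathrm{fl}}(X_{T'},\mu_\ell)$ is unchanged on restricting over $T^\circ$, for each $T'=T^{1/p^a}$. The scheme $X_{T'}$ is a local complete intersection, flat over the regular scheme $T'$. A removed point outside $\Sigma$ is regular of codimension at least $2$. By Lemma \ref{lem:disc}, a removed point on $\Sigma$ has codimension at least $4$. Removing such points changes neither $\Pic$ nor $H^2(\mathbb G_m)_{\mathrm{tors}}$, by the Grothendieck--Lefschetz theorem and \cite[Theorem 7.2.8]{CS}. The Kummer sequence proves the claim.

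By Zariski--Nagata purity and Lemma \ref{lem:PL}, the image of $I_s$ in $\Aut(\bar\Lambda)$ is generated by the reflections in $\bar\Delta_s$. So the sections of $\cF_\ell$ over the generic point of $T$ form the group $\bar\Delta_s^\perp$. By Proposition \ref{prop:lattice} and Lemma \ref{lem:PL}, each such section extends uniquely over every point of codimension $1$. It therefore extends to some $T^\circ$, and any two extensions agree on a smaller $T^\circ$. The claim now gives the first assertion.

Suppose the singular locus of $X_s$ is nonempty and connected. Then $\Sigma_T$ is connected, being proper over a henselian base. It is regular, hence irreducible, and so $\cD_T$ is irreducible. Thus $\bar\Delta_s$ is a single $I_s$-orbit. But each reflection in $\bar\Delta_s$ preserves every connected component of $\bar\Delta_s$, so there is only one component.
\end{proof}

\subsection{A curve of non-minimal equations}\label{ss:nonminimal}
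Fix a surface $X_1$ in $\cW^h_{d-1}(k)$ with squarefree discriminant and squarefree Hasse invariant. Let $L_1$, $a_i$ and $\cG_1$ be its line bundle, coefficients and group scheme, and put $K=k(C)$.

For $P\in C$, let $X_P$ be the surface with line bundle $L_1(P)$ and coefficients $a_i\varpi^i$, where $\varpi$ is the canonical section of $\cO(P)$. It agrees with $X_1$ away from $P$, and it has exactly one singular point. Let $Z\subset C$ be a small open neighborhood of the multiplicative places of $X_1$, containing no supersingular place. Then $P\mapsto X_P$ defines an injective morphism $Z\to\cW_d$.

In the coordinates $z=-x/y$ and $w=-1/y$, the group scheme $\cG_P$ of $X_P$ maps to $\cG_1$ by $(z,w)\mapsto(\varpi z,\varpi^3w)$. This identifies its sections with the sections of $\cG_1$ vanishing at $P$. So for any $Z'\to Z$, with graph $i\colon Z'\to C_{Z'}$, there is an exact sequence of \'etale sheaves on $C_{Z'}$
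\begin{equation}\label{eq:dilate}
0\to\cG_P\to\cG_1\to i_*(\cG_1|_{Z'})\to0 .
\end{equation}
The same sequence for formal groups gives
\begin{equation}\label{eq:Phi}
0\to\widehat\cG_1|_Z\to\Phi(X_P)\to\Phi(X_1)\to0 .
\end{equation}
Hence $h(X_P)=h(X_1)+1$. By Proposition \ref{prop:height}, the curve $Z$ maps into $\cW^h_d\cap\cD$.

\begin{lemma}\label{lem:E8}
The set $\Delta$ contains the simple roots of a root system of type $E_8$.
\end{lemma}

\begin{proof}
Take a place $P\in Z$ of good reduction. Add $\lambda b$ to the coefficient $a_6$ of $X_P$, where $b$ vanishes to order exactly $5$ at $P$. For general $\lambda$ the new surface lies in $\cW^h$, and by Tate's algorithm it has type $II^*$ at $P$. The discriminant of $X_P$ has a zero of order $12$ at $P$ and simple zeros elsewhere, and type $II^*$ requires order at least $10$. So the other zeros of the new discriminant have order at most $2$. The equation is therefore minimal, and the surface has only rational double points.

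Let $s\in\ol\cU$ lie over this surface. Let $Y$ be a simultaneous resolution over a normal ring $R'\subset\cO_s$ finite over the strict henselization, and let $\Theta\subset Y_s$ be an exceptional curve. Its normal bundle is $\cO(-2)$, with $h^0=0$ and $h^1=1$. So $\Theta$ deforms over a closed subscheme of $\Spec R'$ defined by one equation.

The deformed curve is still contracted in $X$, so this subscheme lies over $\cD$. By Krull's theorem it contains a point of codimension $1$, which lies under a nodal $v$ specializing to $s$. Thus $[\Theta]=\pm\delta_v$. Apply this to the eight exceptional curves over $P$.
\end{proof}

\begin{lemma}\label{lem:key}
Let $M\subset\cF_p(\ol K)$ be a subgroup stable under $\Aut(\ol K/K)$, where $\cF_p$ is pulled back to $Z$. Suppose that $M$ lies in the image of $\cF_p(R)$ for every valuation ring $R\subset\ol K$ above a multiplicative place of $X_1$. Then $M=0$.
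\end{lemma}

\begin{proof}
Since $\cG_1$ is semiabelian, multiplication by $p$ on it is faithfully flat. So $\cS_p^{X_1}$ classifies $\cG_1[p]$-torsors. It is finite over $k$, so its points in an integral $k$-scheme come from $k$. By \eqref{eq:dilate} and \eqref{eq:perf}, for a perfect integral $Z$-scheme $Z'$ we obtain
\[
\cF_p(Z')=\bigl\{(\cT,\tau):\ \cT\in H^1_{\mathrm{fl}}(C,\cG_1[p]),\ \tau\in\cT(Z')\bigr\}.
\]
At a multiplicative place the finite part of $\cG_1[p]$ is $\mu_p$. Hence $\cG_1[p](R)=0$, and each $\cT$ has at most one $R$-point.

Let $(\cT,\tau)\in M$. Every Galois conjugate of $\tau$ is an $R$-point of $\cT$, so $\tau$ is Galois invariant. Let $\ker F\subset\cG_1[p]$ be the Frobenius kernel. The quotient $\cT/\ker F$ is generically \'etale over $C$, so $\tau$ gives a $K$-point of it. This point extends over the good places by finiteness, and over the multiplicative places by hypothesis. The preimage in $\cT$ of the resulting section is a $\ker F$-torsor $\mathcal R\to C$.

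Suppose $\mathcal R$ has no section. Then its generic fiber is $\Spec K^{1/p}$, and we get a birational map $\nu\colon C^{1/p}\to\mathcal R$. The sheaf $\Omega^1_{\mathcal R/C}$ is the pullback of $L_1$. The nonzero map $\nu^*\Omega^1_{\mathcal R/C}\to\Omega^1_{C^{1/p}}$ then gives $p(d-1)\le2g-2$, which is false.

So $\cT$ is trivial, and $\tau\in\cG_1[p](R)=0$.
\end{proof}

\begin{proposition}\label{prop:span}
The reduction $\bar\Delta$ of $\Delta$ is connected and spans $\bar\Lambda$. In particular, $\Lambda$ is even.
\end{proposition}

\begin{proof}
It suffices to find a component $\bar\Delta_1$ of $\bar\Delta$ with $\bar\Delta_1^\perp=0$. Indeed, any other component would lie in $\bar\Delta_1^\perp$, and roots are nonzero modulo $\ell$. Then $\Lambda$ is spanned by roots, so it is even.

If $\ell\ne p$, let $s$ lie over the equation $y^2=x^3$. The singular locus of $X_s$ is the connected curve $x=y=0$. The group $\cG$ is a vector group, so $(\cF_\ell)_s=0$. By Proposition \ref{prop:purity}, the component containing $\bar\Delta_s$ will do.

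If $\ell=p$, let $s$ lie over the generic point of $Z$. Since $Z\to\cW$ is injective, the residue field of $s$ can be identified with $\ol K$, and the decomposition group of $s$ surjects onto $\Aut(\ol K/K)$. Let $\bar\Delta_1$ be the component containing the connected set $\bar\Delta_s$, and put $M=\bar\Delta_1^\perp\subset(\cF_p)_s$. The decomposition group preserves $\bar\Delta_s$, hence $\bar\Delta_1$, hence $M$.

A valuation ring $R$ as in Lemma \ref{lem:key} defines a specialization $s'$ of $s$. The set $\bar\Delta_{s'}$ is connected and contains $\bar\Delta_s$, so it lies in $\bar\Delta_1$. Therefore
\[
M\subset\bar\Delta_{s'}^\perp=(\cF_p)_{s'}=\cF_p(R).
\]
Lemma \ref{lem:key} gives $M=0$.
\end{proof}

\subsection{Showing the monodromy is big}
We use the following classification, due to Zalesskii--Serezhkin \cite{ZS} for odd $\ell$ and to McLaughlin \cite{McL} for $\ell=2$. Consider a nondegenerate quadratic space over $\F_\ell$ of even dimension greater than $8$, and an absolutely irreducible group generated by orthogonal reflections. Then the group contains $\Omega$, or it is a symmetric group whose reflections are the transpositions, or it is monomial over $\ol\F_\ell$.

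\begin{proposition}\label{prop:big}
The set $\Delta$ contains every root of $\Lambda$. The closed group $\Gamma$ generated by its reflections contains $\Omega(\Lambda)$.
\end{proposition}

\begin{proof}
\emph{Step 1: every root of $\bar\Lambda$ lifts to $\Delta$.} A nonzero $\Gamma$-stable subspace of $\bar\Lambda\otimes\ol\F_\ell$ is not orthogonal to all of $\bar\Delta$, so it contains an element of $\bar\Delta$. By Proposition \ref{prop:span} it is the whole space. Thus the classification applies.

In the symmetric and monomial cases, a subgroup generated by reflections has only cyclic and alternating composition factors. But Lemma \ref{lem:E8} gives a nonabelian quotient of the Weyl group of $E_8$, which has the composition factor $\Omega_8^+(\F_2)$. So the image of $\Gamma$ contains $\Omega(\bar\Lambda)$, and this group is transitive on roots.

\emph{Step 2: there are $\delta,\ \delta+\ell y\in\Delta$ with $\bar y\notin\F_\ell\bar\delta$.} Suppose not. Let $\alpha,\beta\in\Delta$ be independent modulo $\ell$, and put $c=B(\alpha,\beta)$.
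\begin{itemize}
\item If $c\equiv0\bmod\ell$, comparing $\beta$ with $r_\alpha\beta=\beta-c\alpha$ gives $c\equiv0\bmod\ell^2$.
\item If $c\equiv-1\bmod\ell$ and $\ell$ is odd, the identity $r_\alpha\beta-r_\beta\alpha=(1+c)(\beta-\alpha)$ gives $c\equiv-1\bmod\ell^2$.
\item If $c$ is odd and $\ell=2$, then $c\equiv-1\bmod4$ after possibly negating $\beta$.
\end{itemize}
Since $\dim\bar\Lambda\ge12$, there are five independent roots in $\bar\Lambda$ forming an affine $D_4$ diagram. By Step 1 and the three observations, they lift to $\alpha_0,\dots,\alpha_4\in\Delta$, with $\alpha_0$ central, having the Gram matrix of affine $D_4$ modulo $\ell^2$. Put $y=2\alpha_0+\alpha_1+\dots+\alpha_4$. The affine Weyl group carries $\alpha_0$ to $\alpha_0+\ell y$, so $\Delta$ contains a vector congruent to $\alpha_0+\ell y$ modulo $\ell^2$. This is a contradiction.

\emph{Step 3: congruence subgroups.} For $j\ge1$, let $\mathfrak g_j\subset\operatorname{End}(\bar\Lambda)$ consist of the reductions of those $\xi$ with $1+\ell^j\xi\in\Gamma$. It is an additive group, stable under conjugation by $\Gamma$. Write $u\wedge y$ for the map $x\mapsto B(x,y)u-B(x,u)y$.

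For the pair in Step 2 we have $B(\bar\delta,\bar y)=0$ and $r_{\delta+\ell y}\,r_\delta\equiv1-\ell\,\delta\wedge y\bmod\ell^2$. The stabilizer of $\bar\delta$ in $\Omega(\bar\Lambda)$ acts irreducibly on $\bar\delta^\perp/(\bar\delta^\perp\cap\F_\ell\bar\delta)$. So $\mathfrak g_1$ contains $u\wedge y$ for every root $u\in\bar\Lambda$ and every $y\in u^\perp$. Taking $\ell$th powers shows that every $\mathfrak g_j$ contains these elements. For $\ell=2$ this uses $(u\wedge y)^2=0$.

Let $x\in\bar\Lambda$ be a root. For any root $u\in x^\perp$ other than $x$, choose $y\in u^\perp$ with $B(x,y)=1$. Then $(u\wedge y)x=u$. Such roots $u$ span $x^\perp$, so $\mathfrak g_jx\supset x^\perp$.

\emph{Step 4: conclusion.} Let $\alpha\in\Lambda$ be a root, and suppose $\alpha=\delta+\ell^jy$ with $\delta\in\Delta$ and $j\ge1$. The equality $Q(\alpha)=Q(\delta)$ forces $\bar y\in\bar\delta^\perp$. By Step 3, some element of $\Gamma$ moves $\delta$ to a vector congruent to $\alpha$ modulo $\ell^{j+1}$. Step 1 starts the induction and $\Delta$ is closed, so $\alpha\in\Delta$.

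Finally, products of two reflections in roots generate $\Omega(\Lambda/\ell^e)$ for every $e$. This is \cite[Satz 3]{Kne}, in the form used in \cite[Lemma 3.16]{FLR}.
\end{proof}

\subsection{Proving Theorem \ref{thm:monodromy}}\label{ss:finish}
We now consider all primes together. Let $\Pi=\pi_1(\cW^\circ)$ be the arithmetic fundamental group, and let $\Gamma$ now denote the geometric monodromy group.

\subsubsection{Independence of the primes}
Each $\Omega(\Lambda_\ell(X))$ is topologically perfect. Its only finite simple quotient is the projective group $\mathrm P\Omega$ over $\F_\ell$, and these simple groups are pairwise non-isomorphic. By Proposition \ref{prop:big}, the closed commutator subgroup of $\Gamma$ surjects onto each factor of $\prod_\ell\Omega(\Lambda_\ell(X))$. By Goursat's lemma it is the whole product.

\subsubsection{The determinant}
Let $x\in\cW^\circ(\F_c)$ have squarefree discriminant, where $c$ is a power of $q$. Let $E$ be the corresponding elliptic curve and $(\gamma_\ell)$ its Frobenius. For $\ell\ne p$ we have
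\begin{equation}\label{eq:L}
L(E,s)=\det(1-c^{1-s}\gamma_\ell).
\end{equation}
By \cite{KM} and \cite[II.5.5]{Ill}, the eigenvalues of $\gamma_p$ are those eigenvalues of $\gamma_\ell$ which are $p$-adic units. The remaining eigenvalues are $\alpha_1^{\pm1},\dots,\alpha_h^{\pm1}$, where the $c\alpha_i$ are the Frobenius eigenvalues on the Cartier module of $\Phi$. So all the $\gamma_\ell$, including $\gamma_p$, have the same determinant. By Chebotarev, this holds on all of $\Pi$. Let $\Pi^+\subset\Pi$ be the subgroup of determinant $1$.

\subsubsection{The spinor norm}
Following Zywina \cite{Zyw} and \cite[Proposition 3.17]{FLR}, we read off the spinor norm from the $L$-value. Suppose $L(E,1)\ne0$. Then $L(E,1)=c^{-p_g}\#\Sha(E)$ by the Birch and Swinnerton-Dyer formula \cite{KT}, and $\#\Sha(E)$ is a square \cite{LLR}. The formula of Zassenhaus gives
\[
\spn(\gamma_\ell)=\disc\Lambda_\ell(X)\cdot\det(1-\gamma_\ell)\quad\text{in }\Q_\ell^\times/\Q_\ell^{\times2}.
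\]
For $\ell\neq p$, let $\psi_\ell$ be the $p_g$th power of the cyclotomic character. By \eqref{eq:L}, $\det(1-\gamma_\ell)$ equals $\psi_\ell(\Frob_x)$ modulo squares.

Over $\cW^h$, the group $\Phi$ is $p$-divisible of dimension $p_g$. The determinant of its Dieudonn\'e crystal defines a character $\psi_p\colon\pi_1(\cW^h)\to\Z_p^\times$ with $\prod\alpha_i=c^{-p_g}\psi_p(\Frob_x)$. Since $(1-\alpha)(1-\alpha^{-1})=-\alpha^{-1}(1-\alpha)^2$, we find that $\det(1-\gamma_p)$ equals $(-1)^h\psi_p(\Frob_x)$ modulo squares.

As $4\mid N$ and $N_p=N-2h$, both cases say that
\begin{equation}\label{eq:spinor}
\spn=(-1)^{N_\ell/2}\disc\Lambda_\ell(X)\cdot\psi_\ell\quad\text{modulo squares}
\end{equation}
at $\Frob_x$. By Proposition \ref{prop:big}, the elements with no eigenvalue $1$ at a fixed $\ell\ne p$ form a dense open subset of $\Pi^+$. So by Chebotarev, \eqref{eq:spinor} holds on all of $\Pi^+$.

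Evaluating at the identity shows that $(-1)^{N_\ell/2}\disc\Lambda_\ell(X)$ is a square. An even unimodular $\Z_\ell$-lattice with this property is split. Hence $\spn=\psi_\ell$ on $\Pi^+$. Both characters are trivial on the inertia group of Lemma \ref{lem:PL}, which is not contained in $\Pi^+$. So they agree on $\Pi$. This shows that $\Gamma\subset H_1$, and that Frobenius elements over $\F_q$ lie in $H_q$.

\subsubsection{Conclusion}
We have $H_1/\prod_\ell\Omega(\Lambda_\ell)=\{\pm1\}\times\Z_p^\times/\Z_p^{\times2}$, and inertia supplies the element $(-1,1)$. By \eqref{eq:Phi}, the restriction of $\psi_p$ to $Z$ is, up to inversion, the character of the height one formal group $\widehat\cG_1$. By Igusa's theorem \cite[Theorem 4.3]{Kat}, this character maps the inertia group at a simple zero of the Hasse invariant onto $\Z_p^\times$. So $\psi_p$ is surjective on the geometric fundamental group of $\cW^h$, and hence on that of $\cW^\circ$. Therefore $\Gamma=H_1$. \qed

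\section{The distribution of random kernels}\label{sec:kernels}

The combinatorial results of \cite{FLR} apply to lattices of any even rank. For a finite abelian $\ell$-group $G$ put $c_j=\dim\ell^{j-1}G[\ell^j]$. These numbers determine $G$.

Let $\Lambda$ be an even unimodular $\Z_\ell$-lattice of rank $2m$, and let $\gamma$ be Haar random in a coset of $\Omega(\Lambda)$ of determinant $(-1)^r$, with $r\in\{0,1\}$. Consider the two random groups
\begin{equation}\label{eq:two}
\ker(\gamma-1\mid\Lambda/\ell^e)\qquad\text{and}\qquad(\Z/\ell^e)^r\oplus G_\ell[\ell^e],
\end{equation}
with $G_\ell$ drawn from $\mathscr T_{r,\ell}$. In both cases $c_1\equiv r\bmod2$. We use the following facts.
\begin{enumerate}
\item[(a)] In both cases, $\mathbb E(\ell^{jc_1})=\prod_{i=1}^j(\ell^i+1)$ for $j<m$. For the first group this is the orbit count \cite[Theorem 4.10]{FLR} together with Burnside's lemma. For the second, see \cite[Proposition 2.22]{PR} and \cite[Example 1.12]{FLR}.
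\item[(b)] For the second group, $\Prob(c_1=x)=O(\ell^{-x(x-1)/2})$ \cite[Proposition 2.6]{PR}.
\item[(c)] Given a value $c_1<2m$, the sequence $c_1,\dots,c_e$ is the same Markov chain in both cases \cite[Theorems 5.1 and 5.13]{FLR}.
\end{enumerate}

\begin{proposition}\label{prop:TV}
The total variation distance between the two groups in \eqref{eq:two} is $O(\ell^{-m^2})$, with an absolute implied constant.
\end{proposition}

\begin{proof}
Write $c_1=r+2i$ and $z=\ell^2$. Let $b_j$ be the expectation of the Gaussian binomial coefficient $\binom ij_z$, which is a polynomial of degree $j$ in $z^i$. By (a), the numbers $b_0,\dots,b_{m-1}$ are the same in both cases.

In both cases $b_m=O(\ell^{-m(2m-1)})$. For the first group, $b_m$ is the probability that $\gamma\equiv1\bmod\ell$, which is at most $1/\#\Omega(\Lambda/\ell)$. For the second, use (b) and $\binom im_z=O(z^{m(i-m)})$.

For $u<m$, the $z$-binomial theorem gives
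\[
\mathbf 1_{i=u}=\sum_{j\ge u}(-1)^{j-u}z^{\binom{j-u}2}\binom ju_z\binom ij_z,
\]
and the partial sums are alternately upper and lower bounds. Truncate before $j=m$ and take expectations. The two values of $\Prob(i=u)$ then differ by
\[
O\Bigl(z^{\binom{m-u}2}\,z^{u(m-u)}\,\ell^{-m(2m-1)}\Bigr)=O\bigl(\ell^{-m^2-u(u-1)}\bigr).
\]
Also $\Prob(i\ge m)\le b_m$. Sum over $u$ and apply (c).
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{From Selmer groups to the random kernel model}
We use Chebotarev's theorem in the following form, which comes from applying Deligne's bound to the twists of a cover. Take a finite \'etale Galois cover of a smooth geometrically irreducible variety $S/\F_q$, with geometric monodromy group $\Gamma$. Let $\beta$ be the sum of the compactly supported Betti numbers of a geometric component of the cover. Then for every conjugation-stable subset $A$ of the Frobenius coset,
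\begin{equation}\label{eq:cheb}
\#\{x\in S(\F_q):\Frob_x\in A\}=\frac{\#A}{\#\Gamma}\,q^{\dim S}\bigl(1+O(\beta q^{-1/2})\bigr).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
We may assume that $q$ is large enough for $C$ to have a rational point. All pointed curves of genus $g$ over finite fields occur in one family over a $\Z$-scheme of finite type. Split its base into the part where $n$ is invertible and, for each $p\mid n$, the reduced strata in characteristic $p$ on which $\epsilon$ is constant.

Over each of these finitely many pieces, let $S\subset\cW$ be the open subset where the discriminant is squarefree and, if $p\mid n$, the Brauer height is minimal. It is dense in every fiber, and the sheaves $\cF_{\ell^e}$ for $\ell\mid n$ are locally constant on it. By constructibility, the Betti numbers of the covers used below are bounded uniformly in $q$ and $C$, as are those of $\cW\setminus S$.

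Since $H^1(L^i)=0$ for $i\ge1$, every elliptic curve of height $d$ has a global minimal equation. Isomorphism classes correspond to orbits of minimal equations under a group of coordinate changes whose order does not depend on $L$. The stabilizers have order at most $24$, and order exactly $2$ on $S$. So, with error $O(q^{-1})$, we may draw $E$ from a uniform point of $S(\F_q)$.

Let $r\in\{0,1\}$ be the parity of the analytic rank. By \eqref{eq:L}, the determinant of Frobenius is $(-1)^r$. We may assume $n\ge3$, replacing $n$ by a multiple, so this determinant can be read modulo $n$. By Lemma \ref{lem:selmer}, Theorem \ref{thm:monodromy} and \eqref{eq:cheb}, the distribution of $(r,\Sel_n(E))$ is within $O(q^{-1/2})$ of $\mathrm{RK}_n$.

It remains to bound the proportion of curves of analytic rank at least $2$. We adapt \cite[Proposition 6.3]{FLR}. Choose $\ell\in\{2,3\}$ different from $p$, and put $D=N(N-1)/2$. Let $\Gamma_e$ be the geometric monodromy group modulo $\ell^e$, and $S_e$ the corresponding connected cover of the locus of squarefree discriminant. By Theorem \ref{thm:monodromy}, $\#\Gamma_e\asymp\ell^{eD}$.

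The Galois group of $S_e\to S_1$ is an $\ell$-group. So the pushforward of $\F_\ell$ to $S_1$ is an iterated extension of constant sheaves, and the sum of the Betti numbers of $S_e$ is $O_{g,d}(\#\Gamma_e)$.

The isometries with $1$ as a multiple eigenvalue form a subvariety of the orthogonal group of dimension less than $D$. Its $\Z_\ell$-points have $O(\ell^{e(D-1)})$ reductions modulo $\ell^e$ \cite[Th\'eor\`eme 8]{Ser}. By \eqref{eq:L} and \eqref{eq:cheb}, the proportion in question is
\[
O_{g,d}\bigl(\ell^{-e}+\ell^{e(D-1)}q^{-1/2}\bigr).
\]
With $\ell^e\asymp q^{1/(2D)}$ this is $O_{g,d}(q^{-1/N^2})$.

For the other curves, the algebraic rank equals the analytic rank and $\Sha$ is finite. In analytic rank $0$ this is due to Tate and Milne; see \cite{KT}. In analytic rank $1$ it is a theorem of Qiu \cite{Qiu}, valid in every characteristic. So $\rk E=r$ for these curves, which completes the proof.
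\end{proof}

\subsection{From the random kernel model to the BKLPR distribution}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In $\mathrm{RK}_n$, the integer $r$ is uniform in $\{0,1\}$. Given $r$, the components $\gamma_\ell$ are independent, and each is Haar random in a union of cosets of $\Omega(\Lambda_\ell)$ of determinant $(-1)^r$. Since $\epsilon\le g$, we have $N_\ell/2\ge5d-1$. By Proposition \ref{prop:TV},
\[
\dTV(\mathrm{RK}_n,\mathrm{BKLPR}_n)\ll\sum_{\ell\mid n}\ell^{-(N_\ell/2)^2}\ll2^{-(5d-1)^2}.
\]
Combine this with Theorem \ref{thm:fixed}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:p}]
The Haar measure on $H_q$ projects to the Haar measure on $\Orth(\Lambda_p)$, which does not depend on $q$. For $g=0$ we have $N_p=10d-2$, so (1) follows from Theorem \ref{thm:fixed}.

For (2), choose $e$ with $p^{e-1}G=0$. For curves of rank $r$ with squarefree discriminant, $\Sha(E)[p^\infty]\simeq G$ if and only if $\Sel_{p^e}(E)\simeq(\Z/p^e)^r\oplus G$. Now apply Theorems \ref{thm:fixed} and \ref{thm:main}.
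\end{proof}

\end{document}
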